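# The Conway knot is not slice: a proof by hand

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sevenfold cyclic branched cover of the Conway knot is $(-1)$-surgery on a seven-component link with zero linking numbers. We show that three of the components form the Borromean rings. Hence the cover bounds a 4-manifold with intersection form $-(E_8\oplus I_4)$, and Donaldson's theorem shows that the knot is not slice. The proof uses no computer calculation and no Khovanov or Floer homology.

## 1. Introduction

Let $C$ be the Conway knot $11n34$, and let $\Sigma_n(K)$ be the $n$-fold cyclic cover of $S^3$ branched over a knot $K$.

**Theorem** (Piccirillo [Pi]). *The knot $C$ does not bound a smooth properly embedded disk in $B^4$.*

### Previous proofs

- Piccirillo [Pi] uses handle calculus to construct a much larger knot with the same $0$-trace as $C$. She obtains its Rasmussen invariant from a computer calculation of Khovanov homology.
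- Donatone, Kegel, Lewark and Truöl [DKLT] build on that calculation to show that $C$ has infinite concordance order.
- Golla and Pinzón-Caicedo [GP] give the most direct previous proof, which also yields infinite order. They lift an unknotting curve to present $\Sigma_4(C)$ by surgery, and blow down two components. They find by computer that a remaining component has $\tau=-1$, and deduce that the Heegaard Floer correction term of $\Sigma_4(C)$ is nonzero.
- Grlj [Gr] combines Sano's operator with a Steenrod square on the Khovanov homology of $C$, and evaluates them by computer.

### What is new

In each of these proofs, the decisive step is a machine calculation in a knot homology theory. We replace that step by the following elementary fact.

**Proposition.** *For $n\ge 6$, the manifold $\Sigma_n(C)$, suitably oriented, is obtained by $(-1)$-surgery on every component of a link $\gamma_1\cup\dots\cup\gamma_n\subset S^3$ with zero pairwise linking numbers. The sublink $\gamma_1\cup\gamma_2\cup\gamma_4$ is the Borromean rings.*

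Its proof is an isotopy of a five-crossing graph followed by a few lines of braid algebra. To my knowledge, this gives the first computer-free proof of the Theorem. The only deep input is Donaldson's diagonalization theorem, which is itself a consequence of the theory of correction terms used in [GP]; see [OS1].

Lifting an unknotting curve and passing to a sublink is the strategy of [GP]. The use of Donaldson's theorem on branched covers is classical; see Cochran and Gompf [CoG]. Surgery obstructions from Borromean linking are studied in [GLLM]. The cylinder diagrams of §3 are Turaev's knotoids [Tu], and the hooking pattern of §4 is familiar from Suzuki's $\theta_n$-curves [Su].

### Facts used

We use the classical fact that the Alexander polynomial of $C$ is $\Delta_C=1$, and four general results.

**(F1)** If the intersection form of a closed oriented smooth 4-manifold is negative definite, it is isomorphic over $\mathbb Z$ to $-I$. No assumption on the fundamental group is needed [Do].

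**(F2)** The Borromean rings are the closure of the braid $(\sigma_2\sigma_1^{-1})^3$, and are isotopic to their mirror image. Surgery on them with framings $(-1,-1,-1)$ gives the Poincaré homology sphere, oriented as the boundary of the negative definite $E_8$ plumbing [KS], [GS, Ch. 5].

**(F3)** If $K$ is slice and $n$ is prime, then $\Sigma_n(K)$ bounds a smooth rational homology ball [CaG].

**(F4)** Let $U$ and $\gamma$ be disjoint unknots with linking number $0$, and suppose that $\varepsilon$-surgery on $\gamma$, with $\varepsilon=\pm1$, turns $U$ into $K$. Then $\Sigma_n(K)$ is integer surgery on the $n$ lifts of $\gamma$ to $\Sigma_n(U)=S^3$. Their linking matrix, with framings on the diagonal, is $\varepsilon\Delta_K(S)$. Here $S$ is the $n\times n$ cyclic shift matrix, and $\Delta_K$ is symmetric with $\Delta_K(1)=1$. This is the surgery formula for the Alexander polynomial [Le], [Ro, Chs. 6, 7, 10], with the lifts indexed modulo $n$.

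## 2. The Proposition implies the Theorem

Take $n=7$, and let $E$ be the negative definite $E_8$ plumbing. By (F2), $\partial E$ is the result of the surgery on $\gamma_1\cup\gamma_2\cup\gamma_4$. The other four components have zero linking number with these three, so their linking matrix in the homology sphere $\partial E$ is still $-I_4$. Attach 2-handles to $E$ along them. This gives a smooth 4-manifold $W$ with
$$\partial W=\Sigma_7(C),\qquad Q_W=-(E_8\oplus I_4).$$

Suppose that $C$ is slice. By (F3), we can close $W$ with a rational homology ball. Since $\partial W$ is an integral homology sphere, the closed manifold has intersection form $Q_W$.

This form is negative definite of rank $12$. It has only $8$ vectors of square $-1$, because $E_8$ is even, whereas $-I_{12}$ has $24$. This contradicts (F1). ∎

It remains to prove the Proposition. We write $\sigma_i$ for the braid generators and $T_{i\cdots j}$ for the full twist on the consecutive strands $i,\dots,j$. A box labelled $m$ contains $m$ signed half twists of two horizontal strands.

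## 3. The unknotting arc

```
              ............ α ............
      ┌────┐  :  ┌────┐         ┌────┐  :  ┌────┐
──────┤    ├──p──┤    ├─────────┤    ├──p'─┤    ├────── U
      │  3 │     │ -2 │         │ -3 │     │  2 │
   ┌──┤    ├─────┤    ├──┐   ┌──┤    ├─────┤    ├──┐
   │  └────┘     └────┘  │   │  └────┘     └────┘  │
   └─────────────────────┘   └─────────────────────┘
```
*Figure 1. The knot $U$, whose two ends meet at $\infty$, and the dotted arc $\alpha$.*

The knot $U$ is an unknot, since the twists in each half cancel down to a single kink. Pull $p$ and $p'$ towards each other along $\alpha$, and hook the two fingers together in a clasp. This is the standard diagram $C_{2,1}$ of the Conway knot, with twist regions $3,-2,-3,2$ and a clasp; see [OS2] or [GP, Figure 2]. The two choices of clasp give mirror images, and our argument covers both.

Let $R$ be a thin ribbon along $\alpha$, perpendicular to the page and extending slightly beyond $p$ and $p'$. The knot $U$ pierces $R$ at $p$ and $p'$, in opposite directions. So $\gamma=\partial R$ has linking number $0$ with $U$, and $\varepsilon$-surgery on $\gamma$ creates the clasp, where $\varepsilon=\pm1$.

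To see the branched covers, we straighten $U$. The complement of two points of $U$ in $S^3$ can be identified with $S^2\times\mathbb R$ so that $U$ becomes the two *polar lines*
$$\{\text{south pole},\ \text{north pole}\}\times\mathbb R .$$
We draw arcs in the complement of $U$ by projecting to the cylinder $(\text{equator})\times\mathbb R$. Its coordinates are the longitude $\theta$ and the height $t$. At a crossing, the more northerly strand is on top.

A *zigzag* is the N-shaped path that rises along $\theta=0$ to $(\theta,t)=(0,1)$, descends diagonally to $(3\pi,-1)$, and then rises along $\theta=3\pi$. We also allow translates of this path. On the cylinder, the diagonal crosses each vertical part once. We call the path an *under-zigzag* if the diagonal passes under both times, and an *over-zigzag* if it passes over both times.

**Lemma 1.** *There is an identification of $S^3\setminus\{p,p'\}$ with $S^2\times\mathbb R$ in which $U$ is the pair of polar lines and $\alpha$ is an under-zigzag followed by an over-zigzag.*

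*Proof.* The plane separating the two halves of Figure 1, together with $\infty$, is a sphere meeting $U$ twice and $\alpha$ once. Collapse the ball on its right to a point $q$. This leaves the graph in Figure 2(a), which has three edges from $p$ to $q$:

- $e$, which leaves $p$ through the box labelled $3$;
- $f$, which leaves $p$ through the box labelled $-2$;
- the left half of $\alpha$, which we still call $\alpha$.

```
(a)         ┌─────α────┐        (b)         ┌─────f────┐
    ┌────┐  │  ┌────┐  │            ┌────┐  │  ┌────┐  │
  ──┤    ├──p──┤    ├──q──        ──┤    ├──p──┤    ├──q──
    │  3 │     │ -2 │               │  1 │     │  2 │
  ──┤    ├─────┤    ├─────        ──┤    ├─────┤    ├─────
    └────┘     └────┘               └────┘     └────┘

(c)       ┌────┐          (d)    ┌─────────────────┐ α
  ────q───┤    ├────             │     ┌─────┐     │
     f│   │  3 │           ──f───p──e──│───────────│─────q───f──
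  ────p───┤    ├────                   │     └─────┘     │
          └────┘                       └─────────────────┘
```
*Figure 2. Diagrams (a)–(c) are closed up as two-strand braids, by arcs running below them. In (d), $\alpha$ passes over, under and over $e$.*

**From (a) to (b).** Between $p$ and $q$ there are three strands. Numbered from the top, they form the braid
$$\sigma_2^{-2}=T_{123}^{-1}\cdot\sigma_1\sigma_2^2\sigma_1 .$$
Slide the full twist $T_{123}^{-1}$ to the left past $p$. It changes the box labelled $3$ into a box labelled $1$. Undo the two letters $\sigma_1$ by twisting the vertices $p$ and $q$, which exchanges the positions of $\alpha$ and $f$. The braid $\sigma_2^2$ remains, giving (b).

**From (b) to (c).** The outer region of (b) is a triangle whose corners are $p$, $q$ and the crossing in the first box. Slide $p$ and $q$ along the sides of this triangle to that crossing. Then $f$ shrinks to the short arc joining the two strands of the crossing. Push this arc out of the box to the left, and merge the boxes. This gives (c).

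**From (c) to (d).** All three crossings in (c) are between $\alpha$ and $e$, and they alternate. Going from $p$ to $q$, these two edges meet the crossings in opposite orders. Redrawing the simple closed curve $e\cup f$ as a straight line therefore gives (d), up to reflection.

In (d), take $e$ and $f$ as the south and north polar lines, and let $\theta$ be the angle about the straight line. The arc $\alpha$ first runs towards $q$ in the half-plane $\theta=0$. It then doubles back, winding one and a half times around $e$, and runs on to $q$ in the half-plane $\theta=3\pi$. The winding part is nearer to $e$ than the other two parts. Thus the left half of $\alpha$ is an under-zigzag.

**The right half.** The right half of Figure 1 is a copy of the left half with every crossing changed. Its graph is therefore the mirror image of the one just studied. Call the corresponding edges $e'$ and $f'$; they leave $p'$ through the boxes labelled $-3$ and $2$ respectively.

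Realize this mirror image by reflecting $S^2\times\mathbb R$ in the equator. We get an over-zigzag, with $e'$ north and $f'$ south. The rotation $(\theta,t)\mapsto(3\pi-\theta,-t)$ preserves this diagram and each polar line, so we may put $p'$ at the upper end.

**Gluing.** In Figure 1, $e$ continues into $f'$ through $\infty$, and $f$ continues into $e'$. So south is joined to south, and north to north. Rotate the upper half in $\theta$ to match the ends of $\alpha$. The gluing map is then an orientation-preserving homeomorphism of $S^2$ fixing three points. Every such map is isotopic to the identity relative to those points. Hence the two zigzags are simply stacked. ∎

## 4. The lifts of the unknotting curve

Let $n\ge6$. Since $\Delta_C=1$, (F4) presents $\Sigma_n(C)$ as surgery on the lifts $\gamma_1,\dots,\gamma_n$ of $\gamma$, with linking matrix $\varepsilon I_n$.

The *plat closure* of a six-strand braid is obtained by joining the endpoints in the pairs $12$, $34$, $56$ with caps, at both ends.

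**Lemma 2.** *Up to mirror image, $\gamma_1\cup\gamma_2\cup\gamma_4$ is the plat closure of*
$$w=abcd\,a^{-1}b^{-1}c^{-1}d^{-1},\qquad a=T_{123},\quad b=T_{234},\quad c=T_{45},\quad d=T_{56}.$$

*Proof.* The cover $\Sigma_n(U)$ is drawn on a cylinder of circumference $2\pi n$. The arc $\alpha$ lifts to translates $\alpha_1,\dots,\alpha_n$, spaced $2\pi$ apart.

```
             |     |     |
    |\    |\ |  |\ |     |
    | \   | \|  | \|     |
    |  \  |  |  |  |     |
    |   \ |  |\ |  |\    |        t
    |    \|  | \|  | \   |        ↑
    |     |  |  |  |  \  |        └─→ θ
    |     |\ |  |\ |   \ |
    |     | \|  | \|    \|
    |     |     |
    α1    α2    α3
```
*Figure 3. The lower halves of three consecutive lifts. The diagonals pass under.*

In the lower half, $\alpha_i$ passes over and then under $\alpha_{i-1}$. After that it passes under and then over $\alpha_{i+1}$. It has no other crossings there. So each arc first clasps its predecessor and then its successor, and all these clasps have the same sign. The upper half has the same pattern with every crossing changed.

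Keep only $\alpha_1,\dots,\alpha_5$. Since $n\ge6$, the arc $\alpha_5$ does not clasp $\alpha_1$. We can therefore slide each clasp above the preceding one. Up to mirror image, the five arcs then form the braid
$$\beta=\sigma_1^2\sigma_2^2\sigma_3^2\sigma_4^2\cdot\sigma_1^{-2}\sigma_2^{-2}\sigma_3^{-2}\sigma_4^{-2}.$$

Now consider the ribbon $R$. Near $p$ and $p'$, it meets each level sphere in a circle separating the poles, which we may take to be the equator. Along $\alpha$, it lies flat in the cylinder diagram apart from some number $k$ of full twists. An odd number of half twists is excluded, because it would give $\operatorname{lk}(\gamma,U)=\pm2$.

Thus $\gamma_i$ runs up the right side of $\alpha_i$, across to $\alpha_{i+1}$, down the left side of $\alpha_{i+1}$, and back across. It follows that $\gamma_1\cup\gamma_2\cup\gamma_4$ is the plat closure of $\beta$ with its second strand doubled, and with $k$ full twists between the two copies. Any two strands of $\beta$ have linking number zero, so $\operatorname{lk}(\gamma_1,\gamma_2)=\pm k$. Hence $k=0$.

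Doubling the second strand turns $\sigma_1^2,\sigma_2^2,\sigma_3^2,\sigma_4^2$ into
$$aT_{23}^{-1},\qquad bT_{23}^{-1},\qquad c,\qquad d.$$
The twist $T_{23}$ commutes with $a,b,c,d$, so it cancels from the doubled braid. What remains is $w$. ∎

**Lemma 3.** *The plat closure of $w$ is the Borromean rings.*

*Proof.* Write $u\sim v$ if two braids have isotopic plat closures. A plat closure consists of two balls, each containing three caps, glued by the mapping class of the six-punctured sphere that the braid defines. This gives two rules.

1. *Any of $a,b,d,\sigma_1$ or their inverses may be added or deleted at either end of a word.* Each of these extends over the ball, preserving the caps. Indeed, $\sigma_1$ turns the first cap around. Each of $a,b,d$ is a twist along the boundary of a disk in the ball that meets the caps at most once.
2. *The letter $d=T_{56}$ may be replaced by $T_{1234}$.* On the sphere, a circle around punctures $5,6$ is also a circle around punctures $1,2,3,4$.

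Put $\ell=db^{-1}$. Since $a$ commutes with $c$ and $d$, rule 1 gives
$$w=(aba^{-1})\cdot c\ell c^{-1}\cdot d^{-1}\ \sim\ c\ell c^{-1}\ \sim\ c\ell c^{-1}\ell^{-1}.$$
By rule 2, we may replace $\ell$ by
$$T_{1234}T_{234}^{-1}=\sigma_1\sigma_2\sigma_3^2\sigma_2\sigma_1 .$$
As $c=\sigma_4^2$ commutes with $\sigma_1$ and $\sigma_2$, we obtain
$$w\ \sim\ \sigma_1\sigma_2\,(\sigma_4^2\sigma_3^2\sigma_4^{-2}\sigma_3^{-2})\,\sigma_2^{-1}\sigma_1^{-1}.$$
For $x=\sigma_4$ and $y=\sigma_3$, the braid relation $xyx^{-1}=y^{-1}xy$ gives
$$x^2y^2x^{-2}y^{-2}=x\,(xy^2x^{-1})\,x^{-1}y^{-2}=xy^{-1}x\,(xyx^{-1})\,y^{-2}=(xy^{-1})^3 .$$
Therefore
$$w\ \sim\ \sigma_2\,(\sigma_4\sigma_3^{-1})^3\,\sigma_2^{-1}.$$

In this plat, the three-strand braid $(\sigma_4\sigma_3^{-1})^3$ occupies positions $3,4,5$. Its strands are closed up by arcs through positions $1,2,6$ respectively. The only other crossings, $\sigma_2$ and $\sigma_2^{-1}$, are between the first two closing arcs, and they cancel by a Reidemeister II move. What remains is the ordinary closure of the three-strand braid, which is the Borromean rings. ∎

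**Proof of the Proposition.** We have presented $\Sigma_n(C)$ by surgery on a link with linking matrix $\varepsilon I_n$. By Lemmas 2 and 3, $\gamma_1\cup\gamma_2\cup\gamma_4$ is the Borromean rings. If $\varepsilon=+1$, take the mirror image of the surgery diagram. This reverses the orientation of $\Sigma_n(C)$, makes every framing $-1$, and preserves the Borromean rings. ∎

This completes the proof of the Theorem.

## 5. Complements

Nothing in this section is needed for the Theorem.

### Where mutation is detected

For the slice Kinoshita–Terasaka knot, the boxes in Figure 1 read $3,-2,2,-3$. The upper half of the cylinder diagram is then the reflection of the lower half in a level sphere. So $\beta$ is replaced by the trivial braid
$$\sigma_1^2\sigma_2^2\sigma_3^2\sigma_4^2\cdot\sigma_4^{-2}\sigma_3^{-2}\sigma_2^{-2}\sigma_1^{-2}.$$
Mutation reverses the order of the last four factors.

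### Rational concordance

The Proposition holds for all large $n$, so the same argument strengthens the infinite-order theorem of [DKLT] and [GP].

**Corollary.** *For $m\ge1$, the connected sum of $m$ copies of $C$ bounds no smooth disk in any rational homology ball with boundary $S^3$.*

*Proof.* Suppose that it bounds a disk in such a manifold $V$. Choose a prime $n\ge7$ for which $V$ is $\mathbb F_n$-acyclic. By excision, the exterior of the disk is $\mathbb F_n$-acyclic relative to a meridian. It therefore has an $n$-fold cyclic cover in which the meridian is unwrapped.

This cover is $\mathbb F_n$-acyclic relative to the lifted meridian. Indeed, $\mathbb F_n[\mathbb Z/n]\cong\mathbb F_n[z]/(z^n)$, and the powers of $z$ filter the relative chain complex with quotients equal to the acyclic complex downstairs. Hence the branched cover of $V$ is a rational homology ball, with boundary $\#^m\Sigma_n(C)$.

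As in §2, this boundary also bounds a manifold with form $-(E_8\oplus I_{n-3})^{\oplus m}$. Gluing the two contradicts (F1). ∎

### Comparison with the eleven-crossing diagram

For readers who know $C$ by its braid word, here is a check on the diagram of §3. Number the crossings in the boxes $1,\dots,10$ from left to right. Number the upper and lower crossings of the clasp $11$ and $12$. With minus signs for undercrossings, one choice of clasp has Gauss code

$$1,-2,3,4,-5,-1,2,-3,-11,12,-4,5,-6,7,-8,-9,10,6,-7,8,-12,11,9,-10.$$

Lift the overpass $(3,4)$ across the clasp, and swing the underpass $(8,9)$ beneath the right-hand boxes to their other side. Reusing the labels, we get

$$1,-2,3,4,-5,-1,2,-11,12,5,8,-6,7,-8,-9,10,6,-7,-4,-12,11,-3,-10,9.$$

The overpass $(12,5,8)$ can now be rerouted with two crossings, labelled $5$ and $8$:

$$1,-2,3,-5,4,-1,2,-11,5,8,-6,7,-9,10,-8,6,-7,-4,11,-3,-10,9.$$

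This is the Gauss code of the closure of
$$\sigma_2^3\sigma_1\sigma_3^{-1}\sigma_2^{-2}\sigma_1\sigma_2^{-1}\sigma_1\sigma_3^{-1},$$
the usual braid for the Conway knot [We], with its letters labelled $8,6,7,4,9,1,2,11,3,5,10$.
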